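# The supercritical phase of the $\varphi^4$ model is exponentially mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gunaratnam, Panagiotis, Panis and Severo proved that for every $\beta>\beta_c$, the random cluster representation of the $\varphi^4$ model on $\mathbb Z^d$ has a locally unique macroscopic cluster, uniformly in the boundary condition. We prove that the entire configuration forgets the boundary condition, exponentially fast and in total variation, for every $d\ge2$ and $\beta>\beta_c$. We also prove that the truncated two-point function of the plus state decays exponentially. Among real-valued spin models, such results were known throughout the supercritical phase only for the Ising model. Our proof covers every single-site potential that is a $C^1$, strictly convex, superlinear function of $\varphi^2$. We show that some hypothesis on the single-site measure is necessary.

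## 1. Introduction

### 1.1 Setting

Let $d\ge2$. Distances are in the sup norm $|\cdot|$, and $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$. For $\Lambda\subset\mathbb Z^d$, let $E(\Lambda)$ be the set of nearest-neighbour edges with both endpoints in $\Lambda$, and $\overline E(\Lambda)$ the set of those with at least one. Let $\partial\Lambda$ be the set of sites outside $\Lambda$ with a neighbour in $\Lambda$.

The single-site measure is $\rho(du)\propto e^{-V(u^2)}du$, where

$$V\in C^1([0,\infty))\text{ is strictly convex, and } V'(r)\to\infty\text{ as }r\to\infty. \tag{H}$$

The $\varphi^4$ model is the case $V(r)=gr^2+ar$, with $g>0$ and $a\in\mathbb R$. Hypothesis (H) also covers every even polynomial potential of degree at least 4 whose coefficients of $u^4,u^6,\dots$ are nonnegative, and the potentials $|u|^p+au^2$ with $p>2$.

For finite $\Lambda$ and $h\in\mathbb R^\Lambda$, let $\langle\cdot\rangle_{\Lambda,h}$ be the probability measure proportional to $e^{H_h(\varphi)}\prod_x\rho(d\varphi_x)$, where
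$$H_h(\varphi)=\beta\sum_{xy\in E(\Lambda)}\varphi_x\varphi_y+\sum_{x\in\Lambda}h_x\varphi_x .$$
Boundary values $\mathsf b$ on $\partial\Lambda$ act as the field $h^{\mathsf b}_x=\beta\sum_{y\in\partial\Lambda,\,y\sim x}\mathsf b_y$. The plus state $\langle\cdot\rangle^+_\beta$ is the weak limit of the measures on $\Lambda_n$ with $\mathsf b\equiv n$; logarithmically growing values give the same limit. It is a translation-invariant, ergodic Gibbs measure [LP, PV1]. Put $m^*(\beta)=\langle\varphi_0\rangle^+_\beta$ and $\beta_c=\inf\{\beta:m^*(\beta)>0\}$.

A *boundary condition* $\#=(\xi,\mathsf b)$ consists of a partition $\xi$ of $\partial\Lambda$ and values $\mathsf b\in[0,\infty)^{\partial\Lambda}$. The random cluster measure on $\mathsf a\in[0,\infty)^\Lambda$ and $\omega\in\{0,1\}^{\overline E(\Lambda)}$ is
$$\Psi^\#_{\Lambda,\beta}(d\mathsf a,\omega)\propto 2^{k^\xi(\omega)}\prod_{xy\in\overline E(\Lambda)}f_{\omega_{xy}}(\beta\mathsf a_x\mathsf a_y)\prod_{x\in\Lambda}\rho(d\mathsf a_x). \tag{1}$$
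Here $f_0(u)=e^{-u}$, $f_1(u)=2\sinh u$, and $\mathsf a=\mathsf b$ on $\partial\Lambda$. The number $k^\xi(\omega)$ counts clusters after wiring according to $\xi$.

We write $\Psi^0_{\Lambda,\beta}$ when $\mathsf b\equiv0$, and we usually omit $\beta$. The free and wired infinite-volume limits are $\Psi^0_\beta$ and $\Psi^1_\beta$; the latter is coupled to the plus state. The $\sigma$-algebra $\sigma(\Delta)$ is generated by $\mathsf a|_\Delta$ and $\omega|_{\overline E(\Delta)}$.

### 1.2 Previous results

Let $U(L)$ be the event that an open path crosses $\Lambda_{8L}\setminus\Lambda_L$, and that any two open paths crossing $\Lambda_{4L}\setminus\Lambda_{2L}$ are connected in $\Lambda_{8L}\setminus\Lambda_L$.

**Theorem A** ([GPPS2, GKPPS]). *For every $\beta>\beta_c$,*
$$\lim_{L\to\infty}\inf_\#\Psi^\#_{\Lambda_{10L},\beta}[U(L)]=1.$$

For the $\varphi^4$ model this is the main theorem of Gunaratnam, Panagiotis, Panis and Severo [GPPS2]. The Ising case is due to Bodineau [Bo]. Gunaratnam, Krachun, Panagiotis, Panis and Severo [GKPPS] extended it to every even $\rho$ that is not concentrated at $0$ and satisfies $\int e^{au^2}d\rho<\infty$ for all $a$. This includes (H).

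Theorem A does not say how strongly the law of the configuration depends on $\#$. On this question, [GKPPS] makes two conjectures for $\beta>\beta_c$.

- **Uniqueness** (Conjecture 1 there): $\Psi^0_\beta=\Psi^1_\beta$. This was known for the Ising model, for the $\varphi^4$ model [GPPS1], and in general outside a countable set of $\beta$ [GKPPS].
- **Exponential mixing** (Conjecture 2 there): the bound (3) below. This was known for the Ising model, by Duminil-Copin, Goswami and Raoufi [DGR], with a simpler proof in [GPPS3]. Both proofs use random currents.

As recorded in [GKPPS], exponential mixing and exponential decay of truncated correlations throughout the supercritical phase were open for every other model in this family, including $\varphi^4$.

### 1.3 New results

**Theorem 1.** *Assume (H) and let $\beta>\beta_c$. There are $c,C>0$ with the following property. Let $\Delta\subset\Lambda$ be finite sets and let $r=\operatorname{dist}(\Delta,\Lambda^c)$. For all boundary conditions $\#,\#'$ whose values are at most $e^r$,*
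$$\sup_{A\in\sigma(\Delta)}\big|\Psi^\#_\Lambda[A]-\Psi^{\#'}_\Lambda[A]\big|\le C|\Delta|e^{-cr}. \tag{2}$$
*Moreover, $\inf_\#\Psi^\#_{\Lambda_{10L}}[U(L)]\ge1-Ce^{-cL}$ for all $L$.*

Thus any two measures on $\Lambda_{10L}$ with boundary values at most $e^{2L}$ can be coupled so that, outside an event of exponentially small probability, the two configurations satisfy $U(L)$ and are *identical* on $\Lambda_{8L}$. The new assertion is (2). The bound on $U(L)$ is a routine renormalisation of Theorem A.

**Theorem 2.** *Assume (H).*

*(a) For every $\beta>\beta_c$ we have $\Psi^0_\beta=\Psi^1_\beta=:\Psi_\beta$, and there is $c>0$ such that for all $n\ge1$,*
$$\sup_{A\in\sigma(\Lambda_n),\ B\in\sigma(\Lambda_{2n}^c)}\big|\Psi_\beta[A\cap B]-\Psi_\beta[A]\Psi_\beta[B]\big|\le e^{-cn}. \tag{3}$$

*(b) For every $\beta>\beta_c$ there are $c,C>0$ such that for all $x\in\mathbb Z^d$,*
$$0\le\langle\varphi_0\varphi_x\rangle^+_\beta-m^*(\beta)^2\le Ce^{-c|x|}.$$

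*(c) The function $m^*$ is infinitely differentiable on $(\beta_c,\infty)$.*

Part (a) proves both supercritical conjectures under (H). Consequently the surface-order large deviation bounds of [GKPPS], which assume $\Psi^0_\beta=\Psi^1_\beta$, hold under (H) at every $\beta>\beta_c$. Part (b) and subcritical sharpness [ABF, PV2] give exponential decay of the truncated two-point function at every $\beta\neq\beta_c$.

Hypothesis (H) cannot simply be dropped, because the uniqueness conjecture fails in its stated generality.

**Proposition 3.** *Let $\rho\propto\delta_{-1}+\delta_1+\alpha(\delta_{-2}+\delta_2)$. If $\alpha>0$ is small enough, then $\Psi^0_\beta\ne\Psi^1_\beta$ for some $\beta>\beta_c$.*

### 1.4 Method

Take two independent spin fields $\varphi,\varphi'$ and form the classical duplicate variables $s=(\varphi+\varphi')/\sqrt2$ and $t=(\varphi-\varphi')/\sqrt2$ (see [Le]). We expand the means of $s$ and $t$ with the random walk representation of Brydges, Fröhlich and Spencer [BFS], and compare the two series term by term. Lees and Taggi [LT] used a related switch of spin component for $O(N)$ models in an external field.

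The main new observation is Proposition 9. By convexity of $V$, the ratio of corresponding terms is bounded by a disconnection probability in a ferromagnet made of two copies of the lattice, coupled along the walk. We show that this probability is exponentially small for long walks, using Theorem A, coarse graining in the spirit of [Pi], and sprinkling as in [GPPS2].

**Convention.** Fix $\beta_c<\beta_0<\beta_1<\beta_2$ and let $\beta\in[\beta_1,\beta_2]$. Constants $c,C$ may change from line to line. Unless stated otherwise, they are uniform in $\beta\in[\beta_1,\beta_2]$.

## 2. Tools

### 2.1 Ferromagnets

A *ferromagnet* is a finite graph with couplings $J_e\ge0$, in which each vertex carries either $\rho$ or a measure $\frac12(\delta_a+\delta_{-a})$. Its random cluster measure $\Psi_J$ is defined as in (1), with $J_{xy}$ in place of $\beta$.

A field $h\ge0$ is encoded by couplings $h_x$ to a ghost vertex with spin $\pm1$. We write $\Psi_{\Lambda,h}$ for the resulting measure. If all sites with $\mathsf b>0$ lie in one class of $\xi$, then $\Psi_\Lambda^{(\xi,\mathsf b)}$ agrees inside $\Lambda$ with $\Psi_{\Lambda,h^{\mathsf b}}$.

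We use the following standard facts; see [GPPS2, Section 4 and Lemma 6.7].

- **(F1) Edwards–Sokal coupling.** To sample $\Psi_J$, sample the spins $\varphi$, set $\mathsf a=|\varphi|$, and open edges independently with probabilities $(1-e^{-2J_{xy}\varphi_x\varphi_y})_+$. The signs $\sigma$ of the spins satisfy $\langle\sigma_x\sigma_y\rangle=\Psi_J[x\leftrightarrow y]$.
- **(F2) Markov property.** Let $\Lambda'\subset\Lambda$. Given $\mathsf a$ off $\Lambda'$ and $\omega$ off $\overline E(\Lambda')$, the conditional law under $\Psi_\Lambda^\#$ is $\Psi^{\#'}_{\Lambda'}$, where $\#'$ is the induced boundary condition.
- **(F3) Monotonicity.** The measures are stochastically increasing in the couplings and in the boundary condition.
- **(F4) Sprinkling.** Let $J=J'+J''$ with $J',J''\ge0$. Sample $(\mathsf a,\omega)\sim\Psi_{J'}$, and then let the $\zeta_{xy}$ be independent Bernoulli variables with parameters $\tanh(J''_{xy}\mathsf a_x\mathsf a_y)$. Then $\Psi_J$ dominates the law of $(\mathsf a,\omega\cup\zeta)$.

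We need (F3) and (F4) on a graph other than $\mathbb Z^d$, so we recall why they hold on any graph. The density of $\mathsf a$ is proportional to the Ising partition function $Z$ with couplings $J_{xy}\mathsf a_x\mathsf a_y$. By Griffiths' inequalities, $\partial_{\mathsf a_x}\log Z=\sum_yJ_{xy}\mathsf a_y\langle\sigma_x\sigma_y\rangle$ increases in $(J,\mathsf a)$. The FKG inequality then shows that the law of $\mathsf a$ increases with $J$. Given $\mathsf a$, the configuration $\omega$ is FK-Ising, which increases with the couplings. Since wiring is a limit of large couplings, this gives (F3).

For (F4), split each edge into two parallel edges with couplings $J'$ and $J''$. Given everything else, the second is open with probability at least $\tanh(J''_{xy}\mathsf a_x\mathsf a_y)$. Given $\mathsf a$ and all the second edges, the first edges dominate the FK-Ising model with couplings $J'_{xy}\mathsf a_x\mathsf a_y$. Finally, the law of $\mathsf a$ under $\Psi_J$ dominates its law under $\Psi_{J'}$.

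We also use Griffiths' inequalities for the spin measures, and the fact that $\langle\cdot\rangle_{\Lambda,h}$ is stochastically increasing in $h$.

### 2.2 Moments

More general regularity estimates are in [LP, PV1]. The following is enough here.

**Lemma 4.** *For all finite $\Lambda$, $h\in\mathbb R^\Lambda$ and $x\in\Lambda$,*
$$\langle\varphi_x^2\rangle_{\Lambda,h}\le C\Big(1+\max_y h_y^2e^{-4|x-y|}\Big).$$
*If $B\subset\Lambda$ and $0\le h_y\le Re^{2|x-y|}$ for all $x\in B$ and $y\in\Lambda$, then $\langle\exp\sum_{x\in B}|\varphi_x|\rangle_{\Lambda,h}\le C(R)^{|B|}$.*

*Proof.* Put $v_x=\langle\varphi_x^2\rangle$. Integration by parts gives
$$\langle2\varphi_x^2V'(\varphi_x^2)\rangle=1+\Big\langle\varphi_x\Big(h_x+\beta\sum_{y\sim x}\varphi_y\Big)\Big\rangle .$$
For every $\theta$ we have $2rV'(r)\ge\theta r-C_\theta$. Taking $\theta$ large and using $2ab\le a^2+b^2$, we get
$$v_x\le C+h_x^2+e^{-5}\max_{y\sim x}v_y.$$
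Hence $M=\max_yv_ye^{-4|x-y|}$ satisfies $M\le C+\max_yh_y^2e^{-4|x-y|}+M/e$. This proves the first claim.

Under the second hypothesis, the first claim gives
$$\log\big\langle e^{\sum_B\varphi_x}\big\rangle_{\Lambda,h}=\int_0^1\sum_{x\in B}\langle\varphi_x\rangle_{\Lambda,h+u\mathbf 1_B}\,du\le C(R)|B|.$$
Finally, $e^{|u|}\le2\cosh u$, and Griffiths' first inequality gives $\langle\prod_B\cosh\varphi_x\rangle\le\langle\prod_B(\cosh\varphi_x+\sinh\varphi_x)\rangle$. ∎

### 2.3 Sparse sets

"Connected" refers to nearest-neighbour adjacency, and "$*$-connected" to the adjacency $|x-y|=1$. We use the following fact [DP, Lemma 2.1].

**(T)** If $K\subset\Lambda_m$ is connected and $K'$ is a component of $\Lambda_m\setminus K$, then the set of sites of $K'$ adjacent to $K$ is $*$-connected.

Call $Y\subset\Lambda_m$ *$\kappa$-sparse* if
$$|S\cap Y|\le\kappa\max(|S|,m)\quad\text{for every $*$-connected }S\subset\Lambda_m.$$
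Sparseness parameters add under unions, and any set of at most $\kappa m$ sites is $\kappa$-sparse. Call a set *separated* if its sites are at mutual distance at least 27.

**Lemma 5.** *For every $\kappa>0$ there is $\delta>0$ with the following property. Let $Y\subset\Lambda_m$ be a random set under a finite measure $P$. If $P[S\subset Y]\le C_0\delta^{|S|}$ for all separated $S$, then $P[Y\text{ is not }\kappa\text{-sparse}]\le CC_0e^{-m}$.*

*Proof.* Suppose $Y$ is not $\kappa$-sparse. Enlarging a witness if necessary, we find a $*$-connected set $S$ with $|S|=k\ge m$ and $|S\cap Y|>\kappa k$. One residue class modulo 27 gives a separated subset of $S\cap Y$ of size at least $27^{-d}\kappa k$. There are at most $|\Lambda_m|C_d^k$ choices of $S$ and of this subset. Choose $\delta$ with $C_d\,\delta^{\kappa/27^d}\le e^{-2}$ and sum over $k\ge m$. ∎

Let $I_m=\{(m,j,0,\dots,0):|j|\le m\}$, a segment in a face of $\Lambda_m$.

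**Lemma 6.** *Let $\kappa\le1/4$ and let $Y\subset\Lambda_m$ be $\kappa$-sparse. There is a set $I^\circ\subset I_m\setminus Y$ with $|I_m\setminus I^\circ|\le4\kappa m$ and the following property. Each $b\in I^\circ$ is joined in $\Lambda_m\setminus Y$ to every site of $I^\circ$, and to every connected set $A\subset\Lambda_m$ of diameter at least $\kappa m$.*

*Proof.* Each $*$-component $Q$ of $Y$ has at most $\kappa m$ sites. Its bounding box $R_Q$ therefore has diameter less than $\kappa m$. Since $d\ge2$, the set $\Lambda_m\setminus R_Q$ is connected. Let $O_Q$ be the component of $\Lambda_m\setminus Q$ containing it, and set $I^\circ=I_m\cap\bigcap_QO_Q$.

If $Q$ misses $I_m$, then $I_m\subset O_Q$. Otherwise $|I_m\setminus O_Q|\le|I_m\cap R_Q|\le|Q|$. Let $k$ be the total size of the $*$-components meeting $I_m$. Their union with $I_m$ is $*$-connected, so $k\le\kappa(2m+1+k)$. Hence $|I_m\setminus I^\circ|\le k\le4\kappa m$.

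Let $A$ be a single site of $I^\circ$, or a connected set of diameter at least $\kappa m$. In both cases $A$ meets every $O_Q$. Suppose that $A$ misses the component $K$ of $b$ in $\Lambda_m\setminus Y$. Then $A$ lies in one component $K'$ of $\Lambda_m\setminus K$. The sites of $K'$ adjacent to $K$ belong to $Y$, so by (T) they lie in a single $Q$. Every path from $b$ to $A$ meets this $Q$. This is impossible, because $O_Q$ is connected, avoids $Q$, contains $b$ and meets $A$. ∎

### 2.4 Blocks

Fix $L$. For $n\ge12L$ put $m=\lfloor n/L\rfloor-11$, and call the elements $z\in\Lambda_m$ *blocks*. Let $U_z$ be the translate of $U(L)$ by $Lz$, and let
$$N_z=(Lz+\Lambda_{12L})\cap\Lambda_n .$$
This is a box containing $Lz+\Lambda_{11L}$. If $|z-z'|\ge27$, then $\operatorname{dist}(N_z,N_{z'})\ge3$.

Define $\pi:\Lambda_n\to\Lambda_m$ by letting $\pi(x)_i$ be $\lfloor x_i/L\rfloor$ truncated to $[-m,m]$. Then $x\in N_{\pi(x)}$, and $\pi$ maps connected sets to connected sets. It maps $I_n$ onto $I_m$, and each block has at most $13L$ preimages in $I_n$.

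The long crossing provided by $U_z$ crosses the annulus $Lz'+(\Lambda_{4L}\setminus\Lambda_{2L})$ whenever $|z-z'|\le1$. This gives the usual gluing property.

**(G)** Suppose $U_z$ holds for all $z$ in a $*$-connected set $S$. Then each annulus $Lz+(\Lambda_{4L}\setminus\Lambda_{2L})$, $z\in S$, has an open crossing, and all such crossings are connected within $\bigcup_{z\in S}(Lz+\Lambda_{8L})$.

**Lemma 7.** *For every $\kappa>0$ there are $L$ and $\varepsilon_0>0$ such that the following holds for all $n\ge12L$ and all $G\subset\Lambda_n$. Sample $(\mathsf a,\omega)\sim\Psi^0_{\Lambda_n\setminus G,\beta_0}$. Call a block $z$ bad if either*

- *$N_z\cap G=\emptyset$ and $U_z$ fails, or*
- *$\mathsf a_x<\varepsilon_0$ for some $x\in N_z\setminus G$.*

*Then the set of bad blocks is $\kappa$-sparse with probability at least $1-Ce^{-m}$.*

*Proof.* Apply Lemma 5 with $\kappa/2$ to each of the two kinds of bad block. For the first kind, its hypothesis holds for large $L$, by Theorem A and (F2). For the second kind, (F3) shows that $\mathsf a$ dominates an i.i.d. field with no atom at $0$. So the hypothesis holds once $\varepsilon_0$ is small in terms of $L$. ∎

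## 3. A two-layer bound on differences of magnetisations

Let $\gamma=(\gamma_0,\dots,\gamma_\ell)$ be a nearest-neighbour walk in $\Lambda$, with length $|\gamma|=\ell\ge0$ and endpoint $e(\gamma)=\gamma_\ell$. We also write $\gamma$ for its range. If $\gamma$ visits $x$ exactly $\ell_x$ times, set
$$\lambda_\gamma(d\tau)=\prod_{x\in\gamma}\frac{\tau_x^{\ell_x-1}}{(\ell_x-1)!}\,d\tau_x\prod_{x\notin\gamma}\delta_0(d\tau_x)\qquad\text{on }[0,\infty)^\Lambda .$$
This is the image of Lebesgue measure on $[0,\infty)^{\ell+1}$ under $(u_i)\mapsto\sum_iu_i\mathbf 1_{\gamma_i}$.

The next lemma is the representation of [BFS] in the presence of a field. Squares of vectors are taken coordinatewise.

**Lemma 8.** *Let $F\ge0$ be measurable on $[0,\infty)^\Lambda$, with $F(r)\le C_\theta e^{-\theta\sum_xr_x}$ for every $\theta>0$. For every field $k\ge0$ and every $o\in\Lambda$,*
$$\int s_oF(s^2)e^{H_k(s)}ds=\sum_{\gamma:\,\gamma_0=o}\beta^{|\gamma|}k_{e(\gamma)}\iint F(s^2+2\tau)e^{H_k(s)}\lambda_\gamma(d\tau)\,ds .$$

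*Proof.* Put $T_xF(r)=\int_0^\infty F(r+2u\mathbf 1_x)\,du$. The function $s_x\mapsto T_xF(s^2)$ is absolutely continuous, with derivative $-s_xF(s^2)$. Integration by parts gives
$$\int s_xF(s^2)e^{H_k}ds=\int\Big(k_x+\beta\sum_{y\sim x}s_y\Big)T_xF(s^2)e^{H_k}ds .$$
Iterate this identity. Each application of a $T_x$ divides the bound on $F$ by $2\theta$. The remainder after $N$ steps is therefore $O((d\beta/\theta)^N)$ for large $\theta$, and tends to $0$. ∎

Fix $o\in\Lambda$ and fields $h\ge h'\ge0$. Let $\varphi$ and $\varphi'$ be independent, with laws $\langle\cdot\rangle_{\Lambda,h}$ and $\langle\cdot\rangle_{\Lambda,h'}$, and write $\langle\cdot\rangle$ for their joint law. Set
$$s=\frac{\varphi+\varphi'}{\sqrt2},\qquad t=\frac{\varphi-\varphi'}{\sqrt2},\qquad k^\pm=\frac{h\pm h'}{\sqrt2}.$$
Then $H_h(\varphi)+H_{h'}(\varphi')=H_{k^+}(s)+H_{k^-}(t)$. Also $V(\varphi_x^2)+V(\varphi_x'^2)=W(s_x^2,t_x^2)$, where
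$$W(u,v)=V\Big(\frac{u+v}2+\sqrt{uv}\Big)+V\Big(\frac{u+v}2-\sqrt{uv}\Big).$$
The function $W$ is symmetric, and it grows superlinearly since $W(u,v)\ge2V(\frac{u+v}2)$. Strict convexity of $V$ gives the key property:
$$\text{for fixed }u+v,\quad W(u,v)\text{ is strictly increasing in }uv. \tag{4}$$

Let $Z=\int\exp\big(H_h(\varphi)+H_{h'}(\varphi')-\sum_xW(s_x^2,t_x^2)\big)\,d\varphi\,d\varphi'$. Define a measure on quadruples $(\gamma,\tau,\varphi,\varphi')$ with $\gamma_0=o$ by
$$\mathbf M=\frac1Z\,\beta^{|\gamma|}k^+_{e(\gamma)}\exp\Big(H_h(\varphi)+H_{h'}(\varphi')-\sum_xW(s_x^2+2\tau_x,t_x^2)\Big)\lambda_\gamma(d\tau)\,d\varphi\,d\varphi' .$$
Apply Lemma 8 in the variable $s$, with $t$ fixed. For every bounded measurable $f\ge0$ we get
$$\mathbf M\big[f(s^2+2\tau,t^2)\big]=\big\langle s_o\,f(s^2,t^2)\big\rangle. \tag{5}$$
In particular, $\mathbf M$ has finite mass $\langle s_o\rangle$.

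Call $\Gamma=\big(\gamma,\tau,(|\varphi_x|,|\varphi'_x|)_{x\in\gamma}\big)$ the *decorated walk*. Fix $\Gamma$ and $x\in\gamma$, and put
$$u=\tfrac12(|\varphi_x|+|\varphi'_x|)^2,\qquad v=\tfrac12(|\varphi_x|-|\varphi'_x|)^2.$$
The pair $(s_x^2,t_x^2)$ equals $(u,v)$ if the signs $\sigma_x,\sigma'_x$ of the two spins agree, and $(v,u)$ if they differ. As a function of the signs, $e^{-W(s_x^2+2\tau_x,t_x^2)}$ is therefore proportional to $e^{K_x\sigma_x\sigma'_x}$, where
$$K_x=\tfrac12\big[W(v+2\tau_x,u)-W(u+2\tau_x,v)\big]. \tag{6}$$
The two pairs of arguments have the same sum. The product of the first pair exceeds that of the second by $4\tau_x|\varphi_x||\varphi'_x|$. By (4), $K_x$ is a continuous, strictly positive function of $(\tau_x,|\varphi_x|,|\varphi'_x|)\in(0,\infty)^3$.

So $\Gamma$ defines a ferromagnet, as follows.

- The vertices are two copies of $\Lambda$, called *layers*, and two ghosts $\mathfrak g,\mathfrak g'$ with spins $\pm1$.
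- Sites off $\gamma$ carry $\rho$. Sites on $\gamma$ have the absolute values prescribed by $\Gamma$.
- Each layer has nearest-neighbour couplings $\beta$. The first layer is coupled to $\mathfrak g$ by $h$, and the second to $\mathfrak g'$ by $h'$.
- The two copies of each $x\in\gamma$ are joined by a *rung* with coupling $K_x/(|\varphi_x||\varphi'_x|)$.

Let $\Psi_\Gamma$ be its random cluster measure. The two ghosts are not wired together.

**Proposition 9.** *For all $h\ge h'\ge0$,*
$$\langle\varphi_o\rangle_{\Lambda,h}-\langle\varphi_o\rangle_{\Lambda,h'}\le\sqrt2\;\mathbf M\Big[\mathbf 1\{h_{e(\gamma)}\ne h'_{e(\gamma)}\}\;\Psi_\Gamma[\mathfrak g\not\leftrightarrow\mathfrak g']\Big].$$

*Proof.* The left side is $\sqrt2\langle t_o\rangle$. Lemma 8 in the variable $t$ gives
$$\langle t_o\rangle=\frac1Z\sum_\gamma\beta^{|\gamma|}k^-_{e(\gamma)}\int\exp\Big(H_h(\varphi)+H_{h'}(\varphi')-\sum_xW(s_x^2,t_x^2+2\tau_x)\Big)\lambda_\gamma(d\tau)\,d\varphi\,d\varphi' .$$
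Substitute $\varphi'\to-\varphi'$. This exchanges $s$ and $t$, replaces $h'$ by $-h'$, and preserves $\Gamma$.

Let $Z^\pm(\Gamma)$ be the integral of
$$\exp\Big(H_h(\varphi)+H_{\pm h'}(\varphi')-\sum_xW(s_x^2+2\tau_x,t_x^2)\Big)$$
over the spins off $\gamma$, summed over the signs on $\gamma$. Since $W$ is symmetric, the substitution shows that
$$\langle t_o\rangle=\mathbf M\bigg[\frac{k^-_{e(\gamma)}}{k^+_{e(\gamma)}}\cdot\frac{Z^-(\Gamma)}{Z^+(\Gamma)}\bigg].$$
The first ratio is at most $\mathbf 1\{h_{e(\gamma)}\ne h'_{e(\gamma)}\}$.

Off $\gamma$ we have $\tau_x=0$, so the site weight factorises as $e^{-V(\varphi_x^2)}e^{-V(\varphi_x'^2)}$. Hence, up to a common factor, $Z^+$ and $Z^-$ are the partition functions of the two-layer ferromagnet with equal and with opposite ghost spins. By (F1),
$$\Psi_\Gamma[\mathfrak g\not\leftrightarrow\mathfrak g']=1-\frac{Z^+-Z^-}{Z^++Z^-}=\frac{2Z^-}{Z^++Z^-}.$$
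This is at most 1, so $Z^-\le Z^+$. It follows that $Z^-/Z^+\le\Psi_\Gamma[\mathfrak g\not\leftrightarrow\mathfrak g']$. ∎

## 4. The main estimate

**Proposition 10.** *Let $\eta\in(0,1/3]$ and $R\ge1$. There are $c,C>0$ with the following property. Let $\Lambda\supset\Lambda_n$ be finite, and let $h\ge h'\ge0$ satisfy:*

1. *$h_y\le Re^{2\operatorname{dist}(y,\Lambda_n)}$ for all $y\in\Lambda$;*
2. *$h=h'$ on $\Lambda_{\eta n}$;*
3. *$h'\ge\eta$ on a set $D\subset I_n$ with $|D|\ge\eta n$.*

*Then, for $o\in\Lambda_1$,*
$$0\le\langle\varphi_o\rangle_{\Lambda,h}-\langle\varphi_o\rangle_{\Lambda,h'}\le Ce^{-cn}. \tag{7}$$
*Moreover, if $F=\mathsf a_0$, or $F=\omega_e$ for an edge $e$ containing $0$, then*
$$0\le\Psi_{\Lambda,h}[F]-\Psi_{\Lambda,h'}[F]\le Ce^{-cn}. \tag{8}$$

*Proof.* The lower bounds follow from monotonicity. By Lemma 4 we may assume that $n$ is large. Put $\kappa=\eta/60$, and take $L$ and $\varepsilon_0$ from Lemma 7 applied with $\kappa/4$.

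**Step 1: the decorations are rarely degenerate.** Call $x\in\gamma\cap\Lambda_n$ *degenerate* if one of $\tau_x,|\varphi_x|,|\varphi'_x|$ lies outside $[\varepsilon,1/\varepsilon]$. We claim that for every $\delta>0$ and all small enough $\varepsilon$,
$$\mathbf M[\text{all sites of }A\text{ are degenerate}]\le C\delta^{|A|} \tag{9}$$
whenever the sites of $A\subset\Lambda_n$ are at mutual distance at least 3.

Put $q_y=\varphi_y^2+\varphi_y'^2+2\tau_y=s_y^2+2\tau_y+t_y^2$. Let $T\ge1$ and $B\subset\Lambda\cap\Lambda_{n+1}$. By (5), Cauchy–Schwarz, hypothesis 1 and Lemma 4,
$$\mathbf M[q_y>T^2\ \forall y\in B]=\big\langle s_o\,\mathbf 1\{\varphi_y^2+\varphi_y'^2>T^2\ \forall y\in B\}\big\rangle\le C(Ce^{-T/2})^{|B|}. \tag{10}$$
Taking $B=\emptyset$ shows that $\mathbf M$ has mass at most $C$.

Call a degenerate site *large* if $q>T^2$ at that site or at a neighbour, and *small* otherwise. Let $A'\subset A$. By (10) and a union bound over neighbours, the event that all sites of $A'$ are large has measure at most $C(Ce^{-T/2})^{|A'|}$.

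Suppose $\varepsilon\le T^{-2}$. At a small site $x$, the triple $(\tau_x,\varphi_x,\varphi'_x)$ lies in the box $Q_T=[0,T^2]\times[-T,T]^2$, and one of its coordinates has absolute value less than $\varepsilon$. Condition on a walk $\gamma$ containing $A'$ and on all variables off $A'$. The triples at the sites $x\in A'$ are then independent, with densities proportional to
$$\tau_x^{\ell_x-1}\exp\Big(-W(s_x^2+2\tau_x,t_x^2)+\varphi_x\Big(h_x+\beta\sum_{y\sim x}\varphi_y\Big)+\varphi'_x\Big(h'_x+\beta\sum_{y\sim x}\varphi'_y\Big)\Big).$$
If $q_y\le T^2$ for all $y\sim x$, the exponential factor is bounded above and below on $Q_T$ by positive constants depending on $T$. For the normalised measure $\tau^{\ell_x-1}d\tau\,d\varphi\,d\varphi'$ on $Q_T$, some coordinate has absolute value less than $\varepsilon$ with probability at most $3\varepsilon$, whatever the value of $\ell_x\ge1$. So the event that all sites of $A'$ are small has measure at most $C(C(T)\varepsilon)^{|A'|}$.

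If all sites of $A$ are degenerate, then at least half are large or at least half are small. Sum over the at most $2^{|A|}$ choices of $A'$, and choose first $T$ large and then $\varepsilon$ small. This proves (9).

Let $Y_0=Y_0(\Gamma)$ be the set of blocks $z$ such that $N_z$ contains a degenerate site. For separated $S$, (9) gives $\mathbf M[S\subset Y_0]\le C(|\Lambda_{12L}|\delta)^{|S|}$. By Lemma 5, we can fix $\varepsilon\le\varepsilon_0$ such that
$$\mathbf M[Y_0\text{ is not }\tfrac\kappa4\text{-sparse}]\le Ce^{-m}. \tag{11}$$

**Step 2: many bridges lead from $D$ to the walk.** Fix $\Gamma$ such that $Y_0$ is $\kappa/4$-sparse and $\gamma$ leaves $\Lambda_{\eta n}$. In this step and the next we show that
$$\Psi_\Gamma[\mathfrak g\not\leftrightarrow\mathfrak g']\le Ce^{-cn}. \tag{12}$$
Together with (11), hypothesis 2 and Proposition 9, this proves (7).

Apply (F4) to $\Psi_\Gamma$, taking $J'=\beta_0$ on the edges of $E(\Lambda_n\setminus\gamma)$ in each layer, and $J'=0$ elsewhere. Under $\Psi_{J'}$, the two copies of $\Lambda_n\setminus\gamma$ carry independent configurations with law $\Psi^0_{\Lambda_n\setminus\gamma,\beta_0}$. Let $Y_1$ and $Y_2$ be their sets of bad blocks. By Lemma 7, both are $\kappa/4$-sparse with probability at least $1-Ce^{-m}$. Fix such a realisation of $(\mathsf a,\omega)$.

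A *bridge* is a nearest-neighbour path of blocks $z_0,\dots,z_k$, with $k\ge0$, such that:

- the path avoids $Y_0\cup Y_1\cup Y_2$;
- $N_{z_0}$ meets $D$, and $N_{z_k}$ meets $\gamma$;
- $N_{z_i}$ misses $\gamma$ for $i<k$.

Its *ends* are the boxes $N_{z_0}$ and $N_{z_k}$.

We claim that for every set $X$ of at most $\kappa m/4$ blocks, some bridge avoids $X$. The set $Y=X\cup Y_0\cup Y_1\cup Y_2$ is $\kappa$-sparse, so Lemma 6 provides a set $I^\circ$. Since
$$|\pi(D)|\ge\frac{\eta n}{13L}\ge\frac{\eta m}{13}>4\kappa m,$$
there is a block $b\in\pi(D)\cap I^\circ$. Let $A$ be the image under $\pi$ of the part of $\gamma$ up to its first exit from $\Lambda_{\eta n}$. This set is connected and has diameter at least $\eta m-2\ge\kappa m$. By Lemma 6, a path in $\Lambda_m\setminus Y$ joins $b$ to $A$. Stopping it at the first block $z$ for which $N_z$ meets $\gamma$ gives the required bridge.

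Choose bridges one at a time, each time letting $X$ be the set of blocks within distance 26 of the first or last block of an earlier bridge. After $j$ steps, $|X|\le2j\cdot53^d$. We obtain at least $cm$ bridges, and ends belonging to different bridges are disjoint.

**Step 3: sprinkling.** For each chosen bridge, pick $x\in N_{z_k}\cap\gamma$ and $y\in N_{z_0}\cap D$. Call the bridge *active* if the following edges are all $\zeta$-open:

- all edges inside its two ends, in both layers;
- the rung at $x$;
- the two ghost edges at $y$.

If some bridge is active, then $\mathfrak g\leftrightarrow\mathfrak g'$ in $\omega\cup\zeta$. Indeed, if $k\ge1$, the events $U_{z_0},\dots,U_{z_{k-1}}$ hold in both layers. By (G), each layer then has an $\omega$-cluster meeting both ends. If $k=0$, the ends coincide. In either case $y$ is joined to $x$ in both layers, and the rung and the ghost edges complete the connection.

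All absolute values in the ends are at least $\varepsilon$, and $x$ is not degenerate. Each listed edge is therefore $\zeta$-open with probability at least
$$\tanh\Big(\min\big\{(\beta_1-\beta_0)\varepsilon^2,\ \eta\varepsilon,\ K_{\min}\big\}\Big),$$
where $K_{\min}>0$ is the minimum of (6) over $[\varepsilon,1/\varepsilon]^3$. The number of listed edges is bounded in terms of $L$ and $d$, and different bridges list different edges. So the bridges are active independently, each with probability at least some constant $p>0$. No bridge is active with probability at most $(1-p)^{cm}$. This proves (12), and hence (7).

**Step 4: proof of (8).** Couple the two spin fields so that $\varphi\ge\varphi'$. By (7), $\mathbb E|\varphi_x-\varphi'_x|\le Ce^{-cn}$ for $x\in\Lambda_1$. This gives (8) for $F=\mathsf a_0$.

By (F1), $\Psi_{\Lambda,h}[\omega_{0y}]=\mathbb E\,\psi(\varphi_0\varphi_y)$, where $\psi(u)=(1-e^{-2\beta u})_+$. We have $|\psi(u)-\psi(v)|\le\sqrt{2\beta|u-v|}$, and
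$$|\varphi_0\varphi_y-\varphi_0'\varphi_y'|\le|\varphi_0-\varphi'_0||\varphi_y|+|\varphi'_0||\varphi_y-\varphi'_y|.$$
Cauchy–Schwarz and Lemma 4 now give (8) for $F=\omega_{0y}$. ∎

## 5. Proof of Theorem 1

Proposition 10 requires a positive field on part of a segment. The next lemma shows that the free measure produces such a field by itself.

**Lemma 11.** *There is $\eta\in(0,1/3]$ such that, with $\Psi^0_{\Lambda_n}$-probability at least $1-Ce^{-cn}$, some cluster contains at least $\eta n$ sites $x\in I_n$ with $\beta\mathsf a_x\ge\eta$.*

*Proof.* The event is increasing, so we may use (F4) with $J'=\beta_0$. Apply Lemmas 7 and 6 with $\kappa=1/4$ and $G=\emptyset$. With probability at least $1-Ce^{-m}$, at least $m$ blocks of $I_m$ are joined to one another by paths of blocks that are not bad. Choose a separated subset $S$ of these blocks with $|S|\ge m/27$.

By (G), a single $\omega$-cluster meets every $N_z$ with $z\in S$. Each of these boxes contains a site of $I_n$ and has $\mathsf a\ge\varepsilon_0$ throughout. Independently, each is entirely $\zeta$-open with probability at least some constant $p>0$. By the Chernoff bound, at least $pm/54$ of them are entirely open, with probability at least $1-e^{-cm}$. Take $\eta$ small enough. ∎

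We now prove (2). By the triangle inequality, it suffices to compare $\Psi^\#_\Lambda$ with $\Psi^0_\Lambda$. We may assume that $r$ is large.

**Step 1: single sites and edges.** Let $x\in\Delta\cup\partial\Delta$, and let $F$ be $\mathsf a_x$, or $\omega_e$ for an edge $e$ containing $x$. We claim that
$$0\le\Psi^\#_\Lambda[F]-\Psi^0_\Lambda[F]\le Ce^{-cr}. \tag{13}$$
The lower bound is (F3). Translate so that $x=0$, and put $n=\lfloor r/20\rfloor$. Let $\mathfrak p_n$ be the field on $\Lambda_{2n}$ induced by the constant boundary values $e^n$. Abbreviate $\Psi_{\Lambda_{2n},h}$ to $\Psi_h$.

The field $h^{\mathsf b}$ is at most $Ce^r$, and its support is at distance at least $r/2$ from $\Lambda_{2n+1}$. By (F3) and Lemma 4,
$$\Psi^\#_\Lambda[\mathsf a_y^2]\le C\qquad\text{for }y\in\Lambda_{2n+1}. \tag{14}$$
Hence $\mathsf a\le e^n$ on $\partial\Lambda_{2n}$ outside an event of probability at most $Ce^{-n}$. By (F2), (F3) and Cauchy–Schwarz,
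$$\Psi^\#_\Lambda[F]\le\Psi_{\mathfrak p_n}[F]+Ce^{-cn}. \tag{15}$$

Take $\eta$ from Lemma 11, and let $D\subset I_{2n}$ with $|D|\ge2\eta n$. We use monotonicity and Proposition 10 twice, first at scale $n$ and then at scale $2n$:
$$\begin{aligned}\Psi_{\mathfrak p_n}[F]&\le\Psi_{\mathfrak p_n+\mathbf 1_{I_n}}[F]\le\Psi_{\mathbf 1_{I_n}}[F]+Ce^{-cn},\\ \Psi_{\mathbf 1_{I_n}}[F]&\le\Psi_{\mathbf 1_{I_n}+\eta\mathbf 1_D}[F]\le\Psi_{\eta\mathbf 1_D}[F]+Ce^{-cn}.\end{aligned} \tag{16}$$

Let $B=\Lambda_{2n}+(4n+1)e_1$, a box in $\Lambda$ adjacent to $\Lambda_{2n}$. Under $\Psi^0_\Lambda$, the configuration in $B$ dominates $\Psi^0_B$. Apply Lemma 11 to $B$, after a reflection. With probability at least $1-Ce^{-cn}$, there is a set $D$ as above such that the sites of $D+e_1$ are connected within $B$ and satisfy $\beta\mathsf a\ge\eta$.

On this event, the boundary condition induced on $\Lambda_{2n}$ dominates the one that wires $D+e_1$, has value $\eta/\beta$ there, and has value $0$ elsewhere. That boundary condition gives the measure $\Psi_{\eta\mathbf 1_D}$. By (F2) and (F3),
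$$\Psi^0_\Lambda[F]\ge(1-Ce^{-cn})\min_D\Psi_{\eta\mathbf 1_D}[F]. \tag{17}$$
Since $\Psi_{\eta\mathbf 1_D}[F]\le C$, the bounds (15)–(17) give (13).

**Step 2: total variation.** Take a coupling $(\mathsf a,\omega)\ge(\mathsf a',\omega')$ of $\Psi^\#_\Lambda$ and $\Psi^0_\Lambda$. By (13),
$$\mathbb P[\omega\ne\omega'\text{ on }\overline E(\Delta)]+\sum_{y\in\partial\Delta}\mathbb E|\mathsf a_y-\mathsf a'_y|\le C|\Delta|e^{-cr}. \tag{18}$$

Let $\mu$ be the conditional law of $\mathsf a|_\Delta$ given $\omega$ and $\mathsf a|_{\Delta^c}$. Define $\mu'$ in the same way from $(\mathsf a',\omega')$. Suppose $\omega=\omega'$ on $\overline E(\Delta)$. The functions $\log f_0(u)$ and $\log(f_1(u)/u)$ are 1-Lipschitz. So (1) shows that $d\mu/d\mu'\propto e^{w}$, for a function $w$ that satisfies
$$|w|\le2d\beta T\sum_{y\in\partial\Delta}|\mathsf a_y-\mathsf a'_y|\qquad\text{on }[0,T]^\Delta$$
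for every $T>0$. Comparing the two measures conditioned on $[0,T]^\Delta$, we obtain
$$\|\mu-\mu'\|_{TV}\le\mu\big[\max_\Delta\mathsf a>T\big]+\mu'\big[\max_\Delta\mathsf a>T\big]+4d\beta T\sum_{y\in\partial\Delta}|\mathsf a_y-\mathsf a'_y| .$$
By (14), the first two terms have expectation at most $C|\Delta|/T$. Take expectations with $T=e^{cr/2}$ and use (18). This proves (2).

**Step 3: local uniqueness.** In this step the constants may depend on $\beta$. We bound the probability of $U(N)$ for large $N$. Use blocks in $\Lambda_n$ with $n=10N$ and $L$ a large constant. Let $Y$ be the set of blocks at which $U_z$ fails. By Theorem A, (F2) and Lemma 5, $Y$ is $\frac1{100}$-sparse with probability at least $1-Ce^{-cN}$, uniformly in $\#$. We show that this implies $U(N)$.

Lemma 6 gives a path of blocks outside $Y$ from $\Lambda_{m/20}$ to $I_m$. By (G), there is an open crossing of $\Lambda_{8N}\setminus\Lambda_N$.

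Let $K$ be the union of $\Lambda_{3N/L}$ and the components of $Y$ that meet it or are adjacent to it. Let $K'$ be the component of $\Lambda_m\setminus K$ containing $I_m$, and let $S$ be the set of blocks of $K'$ adjacent to $K$. Then $S$ is disjoint from $Y$, it is $*$-connected by (T), and $3N\le L|z|\le3.2N$ for $z\in S$.

Any open path crossing $\Lambda_{4N}\setminus\Lambda_{2N}$ projects under $\pi$ to a path through some $z\in S$, so it crosses $Lz+(\Lambda_{4L}\setminus\Lambda_{2L})$. By (G), any two such paths are connected in $\Lambda_{8N}\setminus\Lambda_N$. ∎

## 6. Proof of Theorem 2

**(a)** For $N>n$, the restriction of $\Psi^0_{\Lambda_N}$ to $\sigma(\Lambda_n)$ is a mixture of measures $\Psi^\#_{\Lambda_n}$. By Lemma 4, some boundary value exceeds $e^{n/2}$ with probability at most $Ce^{-cn}$. So (2) shows that $(\Psi^0_{\Lambda_n})_n$ converges in total variation on $\sigma(\Delta)$ for every finite $\Delta$. It also shows that the wired measures with $\mathsf b\equiv n$ have the same limit. Hence $\Psi^0_\beta=\Psi^1_\beta$.

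Let $A\in\sigma(\Lambda_n)$, and condition $\Psi^0_{\Lambda_N}$ on the configuration outside $\Lambda_{2n-1}$. By (2), the conditional probability of $A$ is within $Ce^{-cn}$ of the constant $\Psi^0_{\Lambda_{2n-1}}[A]$, outside an event of probability at most $Ce^{-cn}$. Let $N\to\infty$ and approximate $B$ by local events. This bounds the left side of (3) by $Ce^{-cn}$. That side is also at most $1/4$, so (3) holds after decreasing $c$.

**(b)** Put
$$u_n=\langle\varphi_0\rangle_{\Lambda_n,\mathbf 1_{I_n}},\qquad\bar u_n=\langle\varphi_0\rangle_{\Lambda_{2n},\mathfrak p_n}.$$
Argue as in (16), using (7) and the field $\mathbf 1_{I_{2n}}$ in place of $\eta\mathbf 1_D$. This gives $\bar u_n\le u_{2n}+Ce^{-cn}$. Griffiths' inequalities and (7) also give
$$u_n\le\langle\varphi_0\rangle_{\Lambda_{2n},\mathbf 1_{I_n}+\mathbf 1_{I_{2n}}}\le u_{2n}+Ce^{-cn}.$$
By monotonicity, Lemma 4 and the definition of the plus state, $\limsup_nu_n\le m^*$. Summing the last display over the scales $n,2n,4n,\dots$ gives $u_n\le m^*+Ce^{-cn}$. Therefore
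$$\bar u_n\le u_{2n}+Ce^{-cn}\le m^*+C'e^{-cn}. \tag{19}$$

Under the plus state, let $X$ be the conditional expectation of $\varphi_0$ given the spins outside $\Lambda_{2n}$. Lemma 4 and translation invariance give $\langle e^{|\varphi_y|}\rangle^+\le C$ for all $y$. So $\varphi\le e^n$ on $\partial\Lambda_{2n}$ outside an event of probability at most $Ce^{-cn}$. When this holds, $X\le\bar u_n$ by monotonicity. Cauchy–Schwarz gives
$$\langle(X-\bar u_n)_+\rangle^+\le Ce^{-cn}. \tag{20}$$

Since $\langle X\rangle^+=m^*$, the bounds (19) and (20) yield
$$\langle|X-m^*|\rangle^+=2\langle(X-m^*)_+\rangle^+\le Ce^{-cn}.$$
For $|x|>2n$ we conclude that
$$\langle\varphi_0\varphi_x\rangle^+-(m^*)^2=\langle(X-m^*)\varphi_x\rangle^+\le\Big(\langle|X-m^*|\rangle^+\,\langle|X-m^*|\varphi_x^2\rangle^+\Big)^{1/2}\le Ce^{-cn}.$$
Take $n=\lfloor(|x|-1)/2\rfloor$; small $|x|$ are covered by the moment bound. The lower bound in (b) is the FKG inequality.

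**(c)** By (20), $m^*\le\bar u_n+Ce^{-cn}$. With (19), this gives $|u_{2n}-m^*|\le Ce^{-cn}$, uniformly on $[\beta_1,\beta_2]$.

The $k$-th derivative of $u_n$ in $\beta$ is the joint cumulant of $\varphi_0$ and $k$ copies of $\sum_{xy\in E(\Lambda_n)}\varphi_x\varphi_y$. By Lemma 4 and Hölder's inequality, its absolute value is at most $C_kn^{dk}$. Apply the Landau–Kolmogorov inequality on $[\beta_1,\beta_2]$,
$$\|f^{(k)}\|_\infty\le C_k\big(\|f\|_\infty+\|f\|_\infty^{1/2}\|f^{(2k)}\|_\infty^{1/2}\big),$$
to $f=u_{2n+2}-u_{2n}$. The resulting bounds are summable in $n$. Hence $u_{2n}\to m^*$ in $C^k([\beta_1,\beta_2])$ for every $k$. ∎

## 7. Proof of Proposition 3

This is an instance of the classical chessboard argument for first-order transitions [KS].

On a torus of even side $N$, the weight of a spin configuration is
$$\prod_xw(\varphi_x)\prod_{xy}e^{-\beta(\varphi_x-\varphi_y)^2/2},\qquad w(u)=\rho(\{u\})e^{d\beta u^2}.$$
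Call a unit cube $x+\{0,1\}^d$ *rough* if $\varphi$ is not constant on it. If all cubes are rough, then at least $N^d/2^{d-1}$ edges have $|\varphi_x-\varphi_y|\ge1$. The partition function is at least $(\max w)^{N^d}$, so this event has probability at most $(4e^{-\beta/2^d})^{N^d}$.

The torus measure is reflection positive in planes through sites. By the chessboard estimate [FILS], any $k$ given cubes are all rough with probability at most $(4e^{-\beta/2^d})^k$. This bound passes to any subsequential limit $\mu$ as $N\to\infty$. The Peierls argument then gives $\beta_*=\beta_*(d)$ such that
$$\mu[\varphi_0\ne\varphi_x]\le1/4\qquad\text{for all }x,\text{ all }\alpha\text{ and all }\beta\ge\beta_*. \tag{21}$$
Take $\beta_*$ larger than the Ising critical point. Since $\mathsf a\ge1$, we have $\beta_*>\beta_c$.

Suppose that $\Psi^0_\beta=\Psi^1_\beta$ for all $\beta\ge\beta_*$, and put $\vartheta(\beta)=\Psi^0_\beta[\mathsf a_0=2]$. On $[\beta_*,\infty)$, the function $\vartheta$ is an increasing limit of continuous functions (free boxes) and a decreasing limit of continuous functions (wired boxes with $\mathsf b\equiv2$). It is therefore continuous.

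The torus measure lies between the free and wired measures, so $|\varphi|$ has the same law under $\mu$ as under the ergodic plus state. Averaging (21) over $x$ gives $2\vartheta(1-\vartheta)\le1/4$. Thus $\vartheta$ never equals $1/2$.

Conditioning on the neighbours of $0$ shows that $\vartheta(\beta_*)\le\alpha e^{8d\beta_*}$, which is less than $1/2$ for small $\alpha$. Comparison with the model on a single edge shows that $\vartheta(\beta)\to1$ as $\beta\to\infty$. This contradicts the intermediate value theorem. ∎
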